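\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cS}{\mathcal S}

\begin{document}
\begin{center}
{\Large\bf Deformed Calogero-Moser problems and the density\\[1ex] correlations of the Sutherland model at arbitrary coupling}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace*{1cm}

{\small {\bf Abstract.} An exact formula for the dynamical structure factor of the Sutherland model in the thermodynamic limit is found for every real coupling $\theta>0$. It is based on a measure on configurations of infinitely many particles and holes, whose local densities are given by the ground states of the deformed Calogero-Moser problems of type $A(n,m)$. This measure is shown to have a M\"obius symmetry. As consequences, the edge singularities predicted by the nonlinear Luttinger liquid theory and the Forrester-Haldane expansion of the pair correlation function are proved for all couplings, with explicit amplitudes.}

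\section{Introduction}

The Sutherland model \cite{Su} describes $N$ particles on a circle, which we take of length $N$, with the Hamiltonian
$$
H_N=-\sum_{j=1}^N\frac{\partial^2}{\partial x_j^2}+\sum_{i<j}\frac{2\theta(\theta-1)(\pi/N)^2}{\sin^2\frac{\pi}{N}(x_i-x_j)},\qquad \theta>0 .
$$
Its ground state is $\Psi_0=\prod_{i<j}|\sin\frac\pi N(x_i-x_j)|^\theta$, and $\Psi_0^2$ is the circular ensemble with Dyson index $2\theta$. The ground state correlation of the particle density has the form
\begin{equation}\label{corr}
\langle\rho(x,t)\rho(0,0)\rangle=1+\int 2\cos(2\pi px)\,e^{-4\pi^2iEt}\,S_N(dp,dE),
\end{equation}
where $S_N$ is a positive measure on the momenta $p>0$ and the energies $E$. Its limit $S$ as $N\to\infty$ is called the {\it dynamical structure factor}.

For $\theta=\frac12,1,2$ this limit was computed by Simons, Lee and Altshuler \cite{SLA} from integrals over symmetric superspaces. For rational $\theta=m/n$ a formula conjectured by Haldane was obtained by Ha \cite{Ha} and by Lesage, Pasquier and Serban \cite{LPS}. It is an integral over the momenta $u_1,\dots,u_n$ of $n$ particles and $v_1,\dots,v_m$ of $m$ holes, and contains the square of
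\begin{equation}\label{psi}
\psi_{n,m}=\prod_{i<j}(u_i-u_j)^{\theta}\prod_{i<j}(v_i-v_j)^{1/\theta}\prod_{i,j}(u_i+\theta v_j)^{-1}.
\end{equation}
This is the factorized eigenfunction of the rational deformed Calogero-Moser operator of type $A(n-1,m-1)$ of Sergeev and Veselov \cite{SV}, with the deformation parameter $k=-\theta$ and the coordinates $u_i$, $-\theta v_j$. The momentum and the energy are expressed through their deformed Newton sums, and the excited states which contribute fill the fat $(n,m)$-hook.

The values $k=-m/n$ are exceptional in the theory of \cite{SV}. For irrational $\theta$ no finite hook is enough, and as far as we know no formula for $S$ has been found. There are, however, precise predictions for all $\theta$. Haldane's harmonic fluid theory \cite{Hal} gives the decay of the pair correlation function, a statement now called the Forrester-Haldane conjecture (see \cite{F}). The amplitudes in it were found by Gangardt and Kamenev \cite{GK} using replicas. Power singularities of $S$ at the edges of its support were derived by Pustilnik \cite{Pu} from the rational case, and they are a basic prediction of the nonlinear Luttinger liquid theory of Imambekov and Glazman \cite{IG}. Non-rigorous resummations of form factors leading to such singularities and their amplitudes can be found in \cite{KKMST,SPCI}. The closest rigorous results for general $\theta$ known to us concern equal times. Qu and Valk\'o \cite{QV} found a stochastic representation of the pair correlation function and bounds on its decay. Dumaz and Malvy \cite{DM} proved polynomial decay of averaged truncated correlations.

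In this paper we compute $S$ for all $\theta$ and prove these predictions. Consider the Thoma simplex, whose points $\omega=(\alpha,\beta,\gamma)$ consist of two non-increasing non-negative sequences and a number $\gamma\ge0$ with $\sum\alpha_i+\sum\beta_j+\gamma=1$. It carries a probability measure $\Pb$, depending on $\theta$ and defined by the explicit moments (\ref{mom}) below. It is the limit at $z=z'=0$ of the $z$-measures of Kerov, Borodin and Olshanski \cite{Ke,BO}. Put
\begin{equation}\label{pr}
p_\omega(r)=\gamma r+\sum_i\frac{r\alpha_i}{1-r\alpha_i/\theta}+\sum_j\frac{r\beta_j}{1+r\beta_j},\qquad 0<r<\theta/\alpha_1 .
\end{equation}
For almost all $\omega$ this function increases from $0$ to $\infty$. Let $E_\omega(p)$ be the value of $\theta r\,p_\omega'(r)$ at the point where $p_\omega(r)=p$.

\medskip
{\bf Theorem.} {\it For every $\theta>0$ the measures $S_N$ converge vaguely to $S(p,dE)\,dp$, where
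\begin{equation}\label{main}
S(p,dE)=\frac{p^2}{E}\;\Pb\{E_\omega(p)\in dE\}.
\end{equation}
At the edges of the spectrum $S$ has the power behaviour described in Theorem 3. The pair correlation function has a complete asymptotic expansion, in which the leading terms of the harmonics are
$$
1-\frac1{2\pi^2\theta x^2}+\sum_{l\ge1}\frac{2d_l^2\cos2\pi lx}{(2\pi x)^{2l^2/\theta}},\qquad
d_l=\frac{\prod_{j=1}^{l}\Gamma(1+j/\theta)}{\prod_{j=1}^{l-1}\Gamma(1-j/\theta)} .
$$}

The paper is arranged as follows. In section 2 we recall the form factors and the $z$-measures. In section 3 we show that the $n$ fastest particles and $m$ fastest holes are distributed according to $\psi_{n,m}^2$, and use this to pass to the thermodynamic limit. In section 4 we prove the M\"obius symmetry and deduce (\ref{main}). Sections 5 and 6 treat the edge singularities and the large distance expansion.

Throughout $\nu=1/\theta$. The letter $C$ denotes constants which may depend on $\theta$ and change from line to line.

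\section{Form factors and deformed Newton sums.}

For a box $s=(i,j)$ of a partition $\lambda$ put $c(s)=j-1-\theta(i-1)$, and let
$$
(z)_\lambda=\prod_{s\in\lambda}(z+c(s)),
$$
$$
h_\lambda=\prod_{s\in\lambda}(\lambda_i-j+\theta(\lambda_j'-i)+1),\qquad h'_\lambda=\prod_{s\in\lambda}(\lambda_i-j+\theta(\lambda_j'-i)+\theta).
$$
We will work with the weights
$$
m_z(\lambda)=\frac{(z)_\lambda^2}{h_\lambda h'_\lambda}\quad(z\in\mathbb R),\qquad m_*(\lambda)=\lim_{z\to0}\frac{\theta}{z^2}\,m_z(\lambda)\quad(\lambda\ne\emptyset).
$$

Let $P_\lambda$ be the Jack polynomials with Macdonald's parameter $1/\theta$. We take the usual self-adjoint realization of $H_N$. In it the functions $\Psi_0P_\lambda(e^{2\pi ix_1/N},\dots,e^{2\pi ix_N/N})$ with $\lambda_1'\le N$ are orthogonal eigenfunctions, with the excitation energies $4\pi^2E_N(\lambda)$, where
$$
E_N(\lambda)=N^{-2}\sum_{s\in\lambda}(\theta N+2c(s)+1-\theta).
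$$
By \cite[Chapter VI, \S10]{Ma} the power sums $p_r$ and the norms satisfy
$$
\exp\Big(z\sum_r\frac{p_r}r\Big)=\sum_\lambda\frac{(z)_\lambda}{h_\lambda}P_\lambda,\qquad
\frac{\|\Psi_0P_\lambda\|^2}{\|\Psi_0\|^2}=\frac{h_\lambda}{h_\lambda'}W_N(\lambda),
$$
$$
W_N(\lambda)=\prod_{s\in\lambda}\frac{\theta N+c(s)}{\theta N+c(s)+1-\theta}.
$$
The Fourier modes of the density are $p_r/N$ and their conjugates. Differentiating the first formula at $z=0$ we get the finite volume formula of \cite{Ha,LPS}:
\begin{equation}\label{SN}
S_N=\nu\sum_{0<\lambda_1'\le N}\Big(\frac{|\lambda|}N\Big)^2m_*(\lambda)W_N(\lambda)\,\delta_{(|\lambda|/N,\;E_N(\lambda))}.
\end{equation}

The limits of the states will be points of the {\it Thoma cone} $\Omega$. A point $\omega=(u,v,\gamma)$ consists of the {\it particles} $u_1\ge u_2\ge\dots\ge0$, the {\it holes} $v_1\ge v_2\ge\dots\ge0$ and a number $\gamma\ge0$, such that
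$$
p_1(\omega)=\sum u_i+\sum v_j+\gamma<\infty.
$$
Convergence means convergence of all $u_i$, $v_j$ and of $p_1$. The sets $\{p_1\le R\}$ are compact, and $\Omega_1=\{p_1=1\}$ is the Thoma simplex. Symmetric functions become continuous functions on $\Omega$ by means of the deformed Newton sums
$$
p_r(\omega)=\sum u_i^r+(-\theta)^{r-1}\sum v_j^r,\qquad r\ge2 .
$$
Together with $p_1$ they separate points. We write $\lambda/N$ for the point with $u_i=(\lambda_i-i+\frac12)_+/N$, $v_j=(\lambda_j'-j+\frac12)_+/N$ and $\gamma=0$.

It is convenient to encode $\omega$ by the following measure on the real line:
$$
\tau_\omega=\gamma\delta_0+\sum_i1_{[0,u_i]}\,dy+\nu\sum_j1_{[-\theta v_j,0]}\,dy,\qquad p_r(\omega)=\int ry^{r-1}d\tau_\omega .
$$
For $w>\theta v_1$ or $w<-u_1$ put
$$
\Phi(\omega;w)=\exp\int\frac{d\tau_\omega(y)}{w+y}=e^{\gamma/w}\prod_i\Big(1+\frac{u_i}w\Big)\prod_j\Big(1-\frac{\theta v_j}w\Big)^{-\nu}.
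$$

{\bf Lemma.} {\it If $\lambda/N\to\omega$ as $N\to\infty$, then $N^{-1}\sum_{s\in\lambda}\delta_{c(s)/N}\to\tau_\omega$ weakly. In particular $E_N(\lambda)\to E(\omega)$ and, if $v_1<1$, $W_N(\lambda)\to W(\omega)$, where}
$$
E=\theta p_1+p_2=\sum u_i(u_i+\theta)+\theta\sum v_j(1-v_j)+\theta\gamma,\qquad W=\Phi(\omega;\theta)^{\theta-1}.
$$

Indeed, the first $K$ rows and columns produce the first $K$ intervals of each kind in $\tau_\omega$. Every other box has $|c(s)|\le C|\lambda|/K$, and we can let $K\to\infty$. If $v_1<1$, the logarithm of a factor of $W_N$ equals $(\theta-1)/(\theta N+c(s))+O(N^{-2})$, which gives the last claim.

\medskip
We need the following theorem of Kerov, Okounkov and Olshanski \cite{KOO} (see also \cite{BO}). Let $\varphi$ be a linear functional on symmetric functions with $\varphi(1)=1$, $\varphi(p_1f)=\varphi(f)$ and $\varphi(P_\lambda)\ge0$. Then $\varphi$ is the integral over a unique probability measure on $\Omega_1$. This measure is the weak limit of the probability measures which give the mass $n!\,\varphi(P_\lambda)/h_\lambda$ to the point $\lambda/n$, $|\lambda|=n$.

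Let $D$ be the derivation with $Dp_r=rp_{r+1}$. Write the non-zero points of $\Omega$ as $r\omega$ with $r>0$, $\omega\in\Omega_1$.

\medskip
{\bf Proposition 1.} {\it For real $z\neq0$ and $t=\nu z^2$ there are probability measures $\Pb_z$ and $\Pb$ on $\Omega_1$ such that
$$
N^{-t}\sum_\lambda m_z(\lambda)\delta_{\lambda/N}\to M_z=\frac{r^{t-1}dr}{\Gamma(t)}\otimes\Pb_z,\qquad
\sum_\lambda m_*(\lambda)\delta_{\lambda/N}\to M_*=\frac{dr}r\otimes\Pb
$$
vaguely on $\Omega$ and on $\Omega\setminus0$ respectively. The expectation $\Ex$ with respect to $\Pb$ is given by
\begin{equation}\label{mom}
\Ex[P_\lambda]=\frac{\theta}{(|\lambda|-1)!\,h_\lambda'}\prod_{s\ne(1,1)}c(s)^2 ,
\end{equation}
and for every homogeneous symmetric function $f$ of degree $d$}
\begin{equation}\label{ward0}
\Ex\,[Df+(1-\theta)f-(d+1)p_2f]=0 .
\end{equation}

The existence of $\Pb_z$ is known \cite{Ke,BO}. We include it because (\ref{ward0}) comes from the same argument.

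{\bf Proof.} Define a functional by $\langle P_\lambda\rangle=(z)_\lambda(z')_\lambda/h'_\lambda$. For $z=n\theta$ and $z'>(n-1)\theta$ it is the average with respect to the weight
$$
\prod_{i=1}^nu_i^{z'-(n-1)\theta-1}e^{-u_i}\prod_{i<j}|u_i-u_j|^{2\theta},\qquad u_i>0,
$$
by the Laguerre case of Kadell's integral \cite{Ka}. Integration by parts along the fields $\sum u_i\partial_i$ and $\sum u_i^2\partial_i$ gives
$$
\langle p_1f\rangle=(d+\nu zz')\langle f\rangle,\qquad \langle Df\rangle+(z+z'+1-\theta)\langle p_1f\rangle=\langle p_2f\rangle .
$$
Both identities are polynomial in $z,z'$, so they hold for all values.

Take $z'=z$ and put $\varphi_z(f)=\langle f\rangle/(t)_d$, where $(t)_d=t(t+1)\cdots(t+d-1)$. By the first identity $\varphi_z$ satisfies the conditions of the quoted theorem. So does its limit as $z\to0$, which is (\ref{mom}). The corresponding probability measures on partitions of $n$ are $n!\,m_z/(t)_n$ and $n\,m_*$. Since $(t)_n/n!\sim n^{t-1}/\Gamma(t)$, the two limits follow. Dividing the second identity by $(t)_{d+1}$ and letting $z\to0$ we get (\ref{ward0}). Proposition 1 is proved.

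\medskip
The weight $m_0$ is concentrated on the empty partition, so we also put $M_0=\delta_0$.

\section{Particles, holes and the thermodynamic limit.}

Let $\cS$ be the following measure on the set $\{v_1<1\}\subset\Omega\setminus 0$:
\begin{equation}\label{cS}
\cS=\nu\,p_1^2\,W\,M_* .
\end{equation}

{\bf Theorem 1.} {\it The measures $S_N$ converge vaguely on $\{p\ge0\}$ to the image $S$ of $\cS$ under the map $(p_1,E)$.}

\medskip
The proof uses the fact that the removal of the fastest hole or particle only shifts the parameter $z$. Put
$$
a_z=\frac{\Gamma(\theta)}{\Gamma(z)^2},\quad b_z=\frac{\Gamma(\nu)}{\Gamma(-\nu z)^2},\qquad a_*=\Gamma(1+\theta),\quad b_*=\Gamma(1+\nu).
$$

{\bf Proposition 2.} {\it On the set $v_1>0$ write $\omega=(v,\omega')$, where $v=v_1$ and $\omega'$ is obtained by deleting this hole. Then
\begin{equation}\label{hole}
M_z(d\omega)=b_z\,v^{-(2z+1)\nu-1}\,\Phi(\omega';\theta v)^{-2}\,1_{v>v_1(\omega')}\,dv\,M_{z+1}(d\omega').
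\end{equation}
Similarly, on the set $u_1>0$
\begin{equation}\label{part}
M_z(d\omega)=a_z\,u^{2z-\theta-1}\,\Phi(\omega';-u)^{2\theta}\,1_{u>u_1(\omega')}\,du\,M_{z-\theta}(d\omega').
\end{equation}
The same formulas hold for $M_*$, with $z=0$ and the constants $b_*$, $a_*$.}

\medskip
{\bf Proof.} Let $\lambda$ consist of a first column of length $\ell$ and a diagram $\mu$. Comparing the hooks in the first columns of $\lambda$ and of $(1^\ell)$ we find
\begin{equation}\label{fact}
m_z(\lambda)=m_z(1^\ell)\,m_{z+1}(\mu)\,I,\qquad
I=\prod_{s\in\mu}\frac{(\theta\ell+c)(\theta\ell+c+1-\theta)}{(\theta\ell+c+1)(\theta\ell+c+2-\theta)},
\end{equation}
where $c=c(s)$ is computed in $\mu$. Here $0<I\le1$, and
\begin{equation}\label{col}
m_z(1^\ell)=\frac{(-\nu z)_\ell^2}{(\nu)_\ell\,\ell!}=(b_z+o(1))\,\ell^{-(2z+1)\nu-1}.
\end{equation}
Since $z^2+(2z+1)=(z+1)^2$, Proposition 1 shows that the weights $N^{-\nu z^2}m_z(1^\ell)m_{z+1}(\mu)$, placed at the points $(\ell/N,\mu/N)$, converge vaguely on $(0,\infty)\times\Omega$ to the product measure $b_zv^{-(2z+1)\nu-1}dv\,M_{z+1}$.

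Let $(\ell/N,\mu/N)\to(v,\omega')$ with $v\ne v_1(\omega')$. By the Lemma, $I\cdot1_{\ell\ge\mu_1'}$ tends to $\Phi(\omega';\theta v)^{-2}1_{v>v_1(\omega')}$. This factor is bounded, and the set $v=v_1(\omega')$ has product measure zero. This proves (\ref{hole}).

For a first row of length $\ell$ we have in the same way
$$
m_z(\lambda)=\frac{(z)_\ell^2}{(\theta)_\ell\,\ell!}\;m_{z-\theta}(\mu)\prod_{s\in\mu}\frac{(\ell-c)(\ell-c+\theta-1)}{(\ell-c+\theta)(\ell-c+2\theta-1)},
$$
which gives (\ref{part}). Multiplying these finite identities by $\theta/z^2$ and letting $z\to0$ we get the corresponding identities for $m_*$, with the constants $b_*$ and $a_*$ in the asymptotics. The passage to the limit is the same. Proposition 2 is proved.

\medskip
Removing first $m$ holes and then $n$ particles we arrive at the function (\ref{psi}). Put $B_m=b_*b_1\cdots b_{m-1}$.

\medskip
{\bf Corollary.} {\it Let $m\ge1$, $n\ge0$ and $z=m-\theta n$. On the set of configurations with at least $n$ non-zero particles and $m$ non-zero holes
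\begin{multline}\label{hook}
M_*=\theta^{2nm}B_m\prod_{i=0}^{n-1}a_{m-\theta i}\cdot\psi_{n,m}^2\,\prod_{i=1}^nu_i^{\theta+2z-1}\Phi(\omega';-u_i)^{2\theta}\\
\times\prod_{j=1}^mv_j^{\nu-2\nu z-1}\Phi(\omega';\theta v_j)^{-2}\;du\,dv\,M_z(d\omega'),
\end{multline}
where $u_1>\dots>u_n>u_1(\omega')$ and $v_1>\dots>v_m>v_1(\omega')$.}

\medskip
{\bf Remark.} If $\theta=m/n$ in lowest terms, then $z=0$ and $M_z=\delta_0$. Nothing remains after the removal, and (\ref{cS}) becomes the integral of \cite{Ha,LPS}. For irrational $\theta$ the process never stops.

\medskip
We can now prove Theorem 1. Fix $R$ and consider the part of (\ref{SN}) with $|\lambda|\le RN$, on which the energies are bounded. The diagrams with $|\lambda|\le\epsilon N$ contribute $O(\epsilon^2)$, since $\sum_{|\lambda|=n}m_*(\lambda)=1/n$ and $W_N$ is bounded on them. On compact subsets of $\{v_1<1\}\setminus0$ the convergence follows from Proposition 1 and the Lemma. It remains to show that the diagrams with $\lambda_1'>(1-\epsilon)N$ contribute little.

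Let $\lambda$ have exactly $l$ columns longer than $N/2$, of lengths $\ell_1\ge\dots\ge\ell_l$, and let $\mu$ be the rest. Then $l\le2R$. Each box of $\mu$ contributes a factor $1+O(1/N)$ to $W_N$. For $j\le l$ the $j$-th column contributes
$$
\frac{\Gamma(N+1+(j-1)\nu)\,\Gamma(N-\ell_j+j\nu)}{\Gamma(N+j\nu)\,\Gamma(N-\ell_j+1+(j-1)\nu)}\le C\Big(\frac{N-\ell_j+1}N\Big)^{\nu-1},
$$
with $C$ depending on $R$. By (\ref{fact}) and (\ref{col}) we have $m_*(\lambda)\le CN^{-l-\nu l^2}m_l(\mu)$, and the sum of $m_l(\mu)$ over $|\mu|\le RN$ is $O(N^{\nu l^2})$. Summing over the $\ell_j$ with $\ell_1>(1-\epsilon)N$ we get $O((\epsilon+1/N)^\nu)$. This proves Theorem 1, and shows also that $\cS\{p_1\le R\}<\infty$.

\section{M\"obius symmetry and the exact formula.}

The weight $W$ in (\ref{cS}) turns out to be a Jacobian. Consider the action of the maps $y\mapsto y/(1+sy)$ on the coordinates $u_i$, $-\theta v_j$:
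$$
g_s:\quad u_i\mapsto\frac{u_i}{1+su_i},\qquad v_j\mapsto\frac{v_j}{1-s\theta v_j},\qquad\gamma\mapsto\gamma .
$$
This is a homeomorphism of the open set $\Omega^s=\{\omega\neq0:\ 1+su_1>0,\ s\theta v_1<1\}$ onto $\Omega^{-s}$. Put
$$
J_s(\omega)=\exp\Big((\theta-1)\int\frac{s\,d\tau_\omega(y)}{1+sy}\Big),\qquad\text{so that}\quad J_\nu=W .
$$

{\bf Theorem 2.} {\it The map $g_s$ takes the measure $J_sM_*$ on $\Omega^s$ to the measure $M_*$ on $\Omega^{-s}$.}

\medskip
{\bf Proof.} Call a function {\it smooth} if it has the form $\phi(q_{\eta_1},\dots,q_{\eta_j})$, where $q_\eta=\int\eta\,d\tau_\omega$ and $\phi,\eta_1,\dots,\eta_j$ are smooth. We have
$$
q_\eta(g_s\omega)=\int\eta\Big(\frac y{1+sy}\Big)\frac{d\tau_\omega(y)}{(1+sy)^2}.
$$
Hence the derivation $DF=-\partial_sF(g_s\omega)|_{s=0}$ acts by $Dq_\eta=q_{(y^2\eta)'}$, in agreement with $Dp_r=rp_{r+1}$.

We claim that for smooth $F$ with compact support in $\Omega\setminus0$
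\begin{equation}\label{ward}
\int\big(DF+(1-\theta)p_1F\big)\,dM_*=0 .
\end{equation}
Let first $F=\chi(p_1)f$, where $\chi\in C_c^\infty(0,\infty)$ and $f$ is a homogeneous symmetric function of degree $d$. Then the left side equals
$$
\int\chi'(r)r^{d+1}dr\;\Ex[p_2f]+\int\chi(r)r^ddr\;\Ex[Df+(1-\theta)f],
$$
which is zero by (\ref{ward0}). For general $F$ choose $\chi$ with $\chi(p_1)=1$ on the support of $F$, and approximate $\phi$ and the $\eta_i$ by polynomials in the $C^1$ norm on compact sets. This proves (\ref{ward}).

Since $\partial_s\log J_s=(\theta-1)\,p_1\circ g_s$, the operators $F\mapsto F_s=J_s\cdot F\circ g_s$ form a local one-parameter group, and
$$
\partial_sF_s=-DF_s-(1-\theta)p_1F_s.
$$
Let $F$ be smooth with compact support in $\{0<p_1\le R\}$. There is $s_0>0$, depending only on $R$, such that for $|s|\le s_0$ the function $F_s$, extended by zero, is smooth with compact support in $\{0<p_1\le2R\}$. By (\ref{ward}) we have $\int F_s\,dM_*=\int F\,dM_*$ for such $s$. By the Stone-Weierstrass theorem this extends to continuous $F$.

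Finally let $s$ be arbitrary and let $F$ be continuous with compact support $K\subset\Omega^{-s}$. The union of the sets $g_{-s'}K$, for $s'$ between $0$ and $s$, is compact. So we can divide $s$ into small steps and apply the previous case to each of them. Theorem 2 is proved.

\medskip
Now we deduce (\ref{main}). Take $s=\nu$. Then $\Omega^\nu=\{v_1<1\}$ and $\Omega^{-\nu}=\{u_1<\theta\}$, so $WM_*$ is the image of $\frac{dr}r\otimes\Pb$ under the map $(r,\omega)\mapsto g_{-\nu}(r\omega)$, $r<\theta/\alpha_1$. The point $g_{-\nu}(r\omega)$ has
$$
u_i=\frac{r\alpha_i}{1-r\alpha_i/\theta},\qquad v_j=\frac{r\beta_j}{1+r\beta_j},
$$
and its momentum $p=p_1$ is the function (\ref{pr}). For $X=\theta r\,\partial_r$ we have at this point
\begin{equation}\label{flow}
Xu_i=u_i(u_i+\theta),\quad Xv_j=\theta v_j(1-v_j),\quad X\gamma=\theta\gamma,\qquad\text{so}\quad Xp=E .
\end{equation}
Thus $\nu p^2\,dr/r=p^2\,dp/E$.

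The function $p_\omega$ is unbounded unless $\omega$ consists of finitely many holes and nothing else. Such points form a null set by (\ref{hook}), because $M_m\{0\}=0$ for $m\ge1$. Therefore
\begin{equation}\label{disint}
\cS=\frac{p^2}{E_\omega(p)}\,dp\;\Pb(d\omega),\qquad p>0,
\end{equation}
and Theorem 1 gives (\ref{main}).

\medskip
{\bf Remark.} Formula (\ref{main}) contains the well-known sum rule $\int E\,S(p,dE)=p^2$, which was not used in the proof. It also shows that the measure $E\,S(p,dE)$ depends weakly continuously on $p$.

\section{Singularities at the edges of the spectrum.}

Write $p=l+\sigma$, where $l\ge0$ is an integer and $0\le\sigma<1$, and put
$$
E_-=\theta\sigma(1-\sigma),\qquad E_+=p(p+\theta).
$$

{\bf Theorem 3.} {\it The measure $S(p,dE)$ is supported on $[E_-,E_+]$. Near $E_+$ it has the density $(E_+-E)^{\theta-1}F_+(E)$, where $F_+$ is analytic at $E_+$ and
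$$
F_+(E_+)=2^{-\theta}p^{1-2\theta}(1+\nu p)^{\theta-1}.
$$
Let $\sigma\ne0$, and put $a=\nu l^2$, $b=\nu(l+1)^2$. Near $E_-$ the measure has the density $(E-E_-)^{a+b-1}F_-(E)$, where $F_-$ is analytic at $E_-$ and}
$$
F_-(E_-)=\frac{\nu p^2\,\Gamma(1+\nu)\,\sigma^{a-2b-1}(1-\sigma)^{b-2a-1}}{(2\theta)^{a+b}\,\Gamma(a+b)}\prod_{j=1}^l\frac{\Gamma(1+j\nu)^2}{\Gamma(1-j\nu)^2}.
$$

For irrational $\theta$ the last number is never zero. For $\theta=m/n$ in lowest terms it vanishes when $l\ge m$, and then $F_-\equiv0$.

\medskip
{\bf Proof.} On the compact set $\{p_1=p,\ v_1\le1\}$ we have
$$
E=\theta p+\sum u_i^2-\theta\sum v_j^2.
$$
Its maximum $E_+$ is attained only at the single particle $u_1=p$. Its minimum $E_-$ is attained only at $v=(1,\dots,1,\sigma)$, with $l$ ones. So it is enough to study $\cS$ near these two configurations. We do this at fixed $p$. This is legitimate because both $S(p,dE)$ and the expressions below depend continuously on $p$.

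Near the first configuration we use (\ref{part}). The rest $\omega'$ has a small momentum $r$, with radial measure $r^{\theta-1}dr/\Gamma(\theta)$, and $u=p-r$. For a fixed direction of $\omega'$ all the other factors in $\cS$ are analytic in $r$, in a disc independent of the direction. At $r=0$ their product is
$$
\nu p^2a_*\,p^{-\theta-1}(1+\nu p)^{\theta-1}.
$$
The function $E_+-E=2pr+O(r^2)$ is a polynomial in $r$. Taking it as a new variable and averaging over the directions we get the first claim.

Near the second configuration we use (\ref{hook}) with $n=0$, $m=l+1$. Put $w_j=1-v_j$ for $j\le l$, and let
$$
r_L=\sum_{j\le l}w_j,\qquad r_R=p_1(\omega'),\qquad\text{so that}\quad v_{l+1}=\sigma+r_L-r_R.
$$
The factors of $\cS$ which are singular in $w$ form the homogeneous measure
\begin{equation}\label{lag}
\prod_jw_j^{\nu-1}\prod_{i<j}(w_j-w_i)^{2\nu}\,dw,\qquad 0<w_1<\dots<w_l .
\end{equation}
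By the Laguerre form of Selberg's integral (see \cite{F}) its radial part is
$$
L_l\,\frac{r_L^{a-1}dr_L}{\Gamma(a)},\qquad L_l=\prod_{j=1}^l\frac{\Gamma(j\nu)^2}{\Gamma(\nu)} .
$$
For $l=0$ the variable $r_L$ is absent and $L_0=1$. The radial part of $M_{l+1}$ is $r_R^{b-1}dr_R/\Gamma(b)$. The remaining factors are analytic in $(r_L,r_R)$ near zero, uniformly in the directions of $w$ and $\omega'$. At zero their product is
$$
\nu p^2B_{l+1}\,\sigma^{a-b-1}(1-\sigma)^{b-a-1}.
$$
Moreover,
$$
E-E_-=2\theta\big((1-\sigma)r_L+\sigma r_R\big)+\text{quadratic terms}.
$$

On each ray in the quadrant $(r_L,r_R)$ we take $E-E_-$ as the variable, and then integrate over the rays and the directions. This gives a density of the stated form. Its leading coefficient is found by keeping only the linear part of $E-E_-$, and the resulting beta integral contributes the factor
$$
L_l\,(2\theta(1-\sigma))^{-a}(2\theta\sigma)^{-b}/\Gamma(a+b).
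$$
It remains to note that
$$
B_{l+1}L_l=\Gamma(1+\nu)\prod_{j=1}^l\frac{\Gamma(1+j\nu)^2}{\Gamma(1-j\nu)^2}.
$$
Theorem 3 is proved.

\section{Pair correlation function and Haldane's expansion.}

Let $g_N(x)$ be the two-point correlation function of the ensemble $\Psi_0^2$.

\medskip
{\bf Theorem 4.} {\it For every $\theta>0$ the measures $g_N\,dx$ converge vaguely on $\mathbb R\setminus0$ to $g\,dx$, where $g$ is continuous and even. As $x\to+\infty$
\begin{multline}\label{hald}
g(x)\sim1-\frac1{2\pi^2\theta x^2}+\sum_{j\ge2}\frac{c_{0j}}{x^{2j}}\\
+\sum_{l\ge1}\frac{2}{(2\pi x)^{2l^2/\theta}}\,\mathrm{Re}\Big[e^{2\pi ilx}\Big(d_l^2+\sum_{j\ge1}\frac{c_{lj}}{x^j}\Big)\Big]
\end{multline}
with some constants $c_{lj}$. That is, for every $M$ the sum of the finitely many terms of order larger than $x^{-M}$ gives $g$ with an error $O(x^{-M})$.}

\medskip
The idea is to integrate by parts along the flow (\ref{flow}). The momentum is stationary along it only at zero energy, so we need to control the mass of the states of low energy.

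For a configuration with $v_1<1$ let $l$ now be the number of holes greater than $1/2$, and let $\omega'$ be the rest. Put $r_L=\sum_{j\le l}(1-v_j)$ and $r_R=p_1(\omega')$. Then
\begin{equation}\label{low}
p=l-r_L+r_R,\qquad r_L+r_R\le2\nu E .
\end{equation}
For $l\ge1$ put $t=\nu l^2$. By (\ref{hook}), on the set with this value of $l$ the measure $\cS$ is the product of (\ref{lag}), of $M_l(d\omega')$ and of the function
\begin{equation}\label{reg}
\nu p^2B_l\,\Phi(\omega';\theta)^{\theta-1}\prod_{j=1}^lv_j^{-(2l-1)\nu-1}\Phi(\omega';\theta v_j)^{-2}.
\end{equation}
Note that $\nu l^2B_lL_l=d_l^2$.

\medskip
{\bf Proposition 3.} {\it For every integer $M>8$ there is an integer $K\ge1$ such that}
$$
\int_{p>K}(\delta^M+\delta^{M-2})\,d\cS<\infty,\qquad\text{\it where}\quad\delta=\frac{1+\sqrt E}{E}.
$$

{\bf Proof.} Consider the set with a given $l\ge1$ and $E\le T$. In (\ref{reg}) we have $\Phi(\omega';\theta v_j)\ge1$ and $v_j>1/2$. Also $\Phi(\omega';\theta)^{\theta-1}\le e^{Cr_R}$, because the holes of $\omega'$ do not exceed $1/2$. By (\ref{low}) the mass of this set is at most
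$$
e^{Cl^2+CT}\,d_l^2\,\frac{(2\nu T)^{2t}}{\Gamma(t+1)^2}.
$$
Using $|\Gamma(1-y)|^{-1}\le\Gamma(y)$ for $y>0$ and Stirling's formula we get
$$
d_l^2\le l^{2t}e^{Cl^2},\qquad\Gamma(t+1)^2\ge l^{4t}e^{-Cl^2}.
$$
So the mass is at most
\begin{equation}\label{mass}
e^{C_0T}(C_0T/l)^{2\nu l^2},
\end{equation}
where $C_0$ depends only on $\theta$.

If $p>K$ and $E\le1$, then $l\ge K-2\nu$ by (\ref{low}). For large $K$ the sum of (\ref{mass}) over such $l$ is $O(T^{M+1})$, $T\le1$. Hence the integral over $E\le1$ converges.

Now let $T\ge1$. The sum of (\ref{mass}) over $l>2C_0T$ is bounded independently of $T$. For the other $l$ we have $p\le CT$, and by (\ref{disint}) the mass of $\{p\le CT,\ E\ge1\}$ is $O(T^3)$. Thus $\cS\{1\le E\le T\}=O(T^3)$. Since $\delta\le2E^{-1/2}$ for $E\ge1$, the integral over $E\ge1$ converges too. Proposition 3 is proved.

\medskip
We turn to the proof of Theorem 4. Let $S(p)=\Ex[p^2/E_\omega(p)]$ be the total mass of $S(p,dE)$.

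The positive $N$-periodic measure $G_N=g_N\,dx+\sum_j\delta_{jN}$ is given by (\ref{corr}) at time zero. By Theorem 1, for a Schwartz function $f$ whose Fourier transform has compact support
\begin{equation}\label{four}
\int f\,dG_N\to\hat f(0)+\int\hat f(p)S(|p|)\,dp .
\end{equation}
Take such an $f\ge0$ with $f\ge1$ on $[0,1]$. Its translates have the same $|\hat f|$, so $G_N([y,y+1])$ is bounded uniformly in $y$ and $N$. Hence $G_N$ converges, vaguely and as tempered distributions, to a measure with the Fourier transform $\delta_0+S(|p|)\,dp$. So for $x\ne0$ we have to study the distribution
$$
g(x)-1=2\,\mathrm{Re}\int_0^\infty S(p)\,e^{2\pi ipx}dp .
$$

Fix $M>8$ and $K$ as in Proposition 3. Let $\chi(E)$ be smooth, equal to $1$ near zero and to $0$ for $E\ge\theta/10$. Write
$$
S(p)=S_0(p)+\dots+S_K(p)+Q(p),
$$
where $S_l$ is the contribution of the configurations with the given $l$, weighted by $\chi(E)$. On the support of $\chi$ we have $|p-l|\le1/5$. Therefore
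$$
Q(p)=\Ex[\zeta\,p^2/E],\qquad\zeta=1-\chi(E)\,1_{p<K+1/2}.
$$
For almost every $\omega$ the function $\zeta p^2/E$ is smooth in $p$. It vanishes for small $p$, uniformly in $\omega$.

We first show that $Q$ is negligible. By (\ref{flow}), $X^{j+1}u_i$ equals $Xu_i$ times a polynomial of degree $j$ in $u_i$, and similarly for the holes. Since $u_1^2\le E$ and $v_1<1$, we get
$$
|X^jE|\le C_jE(1+\sqrt E)^j .
$$
As $\partial_p=E^{-1}X$, induction in $j$ gives
$$
|\partial_p^jE|\le C_jE\delta^j,\qquad|\partial_p^jE^{-1}|\le C_jE^{-1}\delta^j .
$$
For $p\le K+\frac12$ the energy is bounded above and away from zero on the support of $\zeta$, so there $\partial_p^M(\zeta p^2/E)$ is bounded. For $p>K+\frac12$ this derivative is at most $C_M(\delta^M+\delta^{M-2})\,p^2/E$. By (\ref{disint}) and Proposition 3 the $M$-th distributional derivative of $Q$ is integrable. Hence away from $x=0$ the Fourier transform of $Q$ is continuous and is $O(|x|^{-M})$.

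Next, by (\ref{cS}), for $p<1/4$
$$
S_0(p)=\nu p\;\Ex[\chi(E(p\omega))\,W(p\omega)],
$$
and $S_0(p)=0$ for $p>1/5$. This function is smooth on $[0,\infty)$ and $S_0'(0)=\nu$. Integration by parts gives an expansion of its cosine transform in even powers of $1/x$, with the first term $-2\nu/(2\pi x)^2$.

Finally let $l\ge1$. We use (\ref{reg}) and average over the directions of $w$ and $\omega'$, as in the previous section. This gives
$$
\int S_l(p)e^{2\pi ipx}dp=e^{2\pi ilx}\iint\frac{(r_Lr_R)^{t-1}}{\Gamma(t)^2}\,f_l(r_L,r_R)\,e^{2\pi ix(r_R-r_L)}\,dr_L\,dr_R .
$$
Here $f_l$ is smooth with compact support on the closed quadrant, and
$$
f_l(0,0)=\nu l^2B_lL_l=d_l^2.
$$
By Erd\'elyi's lemma \cite{Er}, for smooth $f$ with compact support
$$
\int_0^\infty\frac{r^{t-1}}{\Gamma(t)}f(r)e^{\pm2\pi ixr}dr\sim\sum_{j\ge0}\frac{(t)_jf^{(j)}(0)}{j!}\,(\mp2\pi ix)^{-t-j},
$$
uniformly for $f$ in bounded sets of such functions. Applying it in both variables we obtain the $l$-th harmonic in (\ref{hald}). Its coefficients do not depend on $\chi$ or $K$. Since $M$ is arbitrary, Theorem 4 is proved.

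\medskip
{\bf Corollary.} {\it If $\theta<1$, then $g(x)-1$ is asymptotic to $-1/(2\pi^2\theta x^2)$. If $\theta>1$, then}
$$
g(x)-1=\frac{2\,\Gamma(1+1/\theta)^2\cos2\pi x+o(1)}{(2\pi x)^{2/\theta}} .
$$

For $\theta=\frac12,1,2$ the first harmonic in (\ref{hald}) is $\cos2\pi x$ divided by $2\pi^4x^4$, $2\pi^2x^2$ and $4x$ respectively. This agrees with the classical formulas for the orthogonal, unitary and symplectic ensembles (see \cite{F}).

\section*{Concluding remarks.}

For $\theta=\frac12,1,2$ the density correlation is an integral over a symmetric superspace, and for rational $\theta$ it is an integral with the weight of one deformed root system $A(n-1,m-1)$. We have seen that for general $\theta$ the same role is played by the measure $M_*$, which combines all these systems through (\ref{hook}). The thermodynamic limit needs only this structure. The closed formula and the pointwise expansion need the M\"obius symmetry as well.

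Several questions are not treated here. We have not described the singularities of $S$ inside its support, the long time behaviour of (\ref{corr}), or the correlations of three and more densities. It would also be interesting to find the analogue of Theorem 2 for the deformed systems of type $BC(n,m)$, which should govern the correlations near a boundary.

\begin{thebibliography}{99}

\bibitem{BO} A. Borodin, G. Olshanski, {\it Z-measures on partitions and their scaling limits.} European J. Combin. {\bf 26} (2005), 795--834.

\bibitem{DM} L. Dumaz, M. Malvy, {\it Long-range correlation of the Sine$_\beta$ point process.} Preprint, 2026.

\bibitem{Er} A. Erd\'elyi, {\it Asymptotic expansions.} Dover, 1956.

\bibitem{F} P.J. Forrester, {\it Log-gases and random matrices.} Princeton Univ. Press, 2010.

\bibitem{GK} D.M. Gangardt, A. Kamenev, {\it Replica treatment of the Calogero-Sutherland model.} Nucl. Phys. B {\bf 610} (2001), 578--594.

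\bibitem{Ha} Z.N.C. Ha, {\it Fractional statistics in one dimension: view from an exactly solvable model.} Nucl. Phys. B {\bf 435} (1995), 604--636.

\bibitem{Hal} F.D.M. Haldane, {\it Effective harmonic-fluid approach to low-energy properties of one-dimensional quantum fluids.} Phys. Rev. Lett. {\bf 47} (1981), 1840--1843.

\bibitem{IG} A. Imambekov, L.I. Glazman, {\it Phenomenology of one-dimensional quantum liquids beyond the low-energy limit.} Phys. Rev. Lett. {\bf 102} (2009), 126405.

\bibitem{Ka} K.W.J. Kadell, {\it The Selberg-Jack symmetric functions.} Adv. Math. {\bf 130} (1997), 33--102.

\bibitem{Ke} S.V. Kerov, {\it Anisotropic Young diagrams and Jack symmetric functions.} Funct. Anal. Appl. {\bf 34} (2000), 41--51.

\bibitem{KOO} S. Kerov, A. Okounkov, G. Olshanski, {\it The boundary of the Young graph with Jack edge multiplicities.} Internat. Math. Res. Notices (1998), no. 4, 173--199.

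\bibitem{KKMST} N. Kitanine, K.K. Kozlowski, J.M. Maillet, N.A. Slavnov, V. Terras, {\it Form factor approach to dynamical correlation functions in critical models.} J. Stat. Mech. (2012), P09001.

\bibitem{LPS} F. Lesage, V. Pasquier, D. Serban, {\it Dynamical correlation functions in the Calogero-Sutherland model.} Nucl. Phys. B {\bf 435} (1995), 585--603.

\bibitem{Ma} I.G. Macdonald, {\it Symmetric functions and Hall polynomials.} 2nd edition, Oxford Univ. Press, 1995.

\bibitem{Pu} M. Pustilnik, {\it Dynamic structure factor of the Calogero-Sutherland model.} Phys. Rev. Lett. {\bf 97} (2006), 036404.

\bibitem{QV} Y. Qu, B. Valk\'o, {\it On the pair correlation function of the Sine$_\beta$ process.} Preprint, 2025.

\bibitem{SV} A.N. Sergeev, A.P. Veselov, {\it Deformed quantum Calogero-Moser problems and Lie superalgebras.} Comm. Math. Phys. {\bf 245} (2004), 249--278.

\bibitem{SPCI} A. Shashi, M. Panfil, J.-S. Caux, A. Imambekov, {\it Exact prefactors in static and dynamic correlation functions of one-dimensional quantum integrable models.} Phys. Rev. B {\bf 85} (2012), 155136.

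\bibitem{SLA} B.D. Simons, P.A. Lee, B.L. Altshuler, {\it Exact description of spectral correlators by a quantum one-dimensional model with inverse-square interaction.} Phys. Rev. Lett. {\bf 70} (1993), 4122--4125.

\bibitem{Su} B. Sutherland, {\it Exact results for a quantum many-body problem in one dimension, I, II.} Phys. Rev. A {\bf 4} (1971), 2019--2021; {\bf 5} (1972), 1372--1376.

\end{thebibliography}
\end{document}
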